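\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\A{\mathcal A}
\def\area{\operatorname{area}}
\def\vol{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\title[Sharp bounds for the minimal surface entropy]{Sharp bounds for the minimal surface entropy without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two sharp upper bounds for the entropy of equidistributed minimal surfaces in a closed hyperbolic three-manifold. One involves the geodesic stretch and the volume, and the other only the volume entropy. Both hold for every Riemannian metric, with equality exactly in constant curvature.

As a consequence, the Marques--Neves inequality for the Liouville entropy extends from negative curvature to all metrics without conjugate points. We show that it fails for general metrics.
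\end{abstract}

\maketitle

\section{Introduction}

Let $M=\H^3/\Gamma$ be a closed orientable hyperbolic three-manifold with hyperbolic metric $\bar g$, and let $g$ be any smooth Riemannian metric on $M$.

The minimal surface entropy $E(g)$ of Calegari, Marques and Neves \cite{CMN} measures how the number of nearly Fuchsian surface subgroups of $\Gamma$ grows with their least $g$-area. In \cite{MN}, Marques and Neves introduced the variant $E_{\bar\nu}(g)\leq E(g)$, which counts only nearly equidistributed surfaces. Both are equal to $2$ at $\bar g$, and their definitions are recalled in Section \ref{prelim}. Theorem 1.2 of \cite{MN} states that if $g$ has negative sectional curvature and $h_L(g)$ is the Liouville entropy of its geodesic flow, then
\begin{equation}\label{MN}
E_{\bar\nu}(g)\,h_L(g)\vol_g(M)\leq 4\vol_{\bar g}(M),
\end{equation}
and equality forces constant curvature.

In this paper we obtain sharp bounds that require nothing of $g$. Let $h(g)$ be the volume entropy, and let $i(g,\bar g)$ be the geodesic stretch of Croke and Fathi \cite{CF}.

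\begin{thm}\label{main}
For every Riemannian metric $g$ on $M$:
\begin{itemize}
\item[(i)] $E_{\bar\nu}(g)\,i(g,\bar g)\vol_g(M)\leq 2\vol_{\bar g}(M)$;
\item[(ii)] $E_{\bar\nu}(g)\leq \frac12\, h(g)^2$.
\end{itemize}
In each of the two inequalities, equality holds if and only if $g$ has constant sectional curvature.
\end{thm}

For negatively curved metrics, (i) is a step in the proof of \eqref{MN} in \cite{MN}. To our knowledge, (ii) is new even for metrics close to $\bar g$. The known bound in terms of $h(g)$ alone is \cite[Theorem 1.1]{CMN},
\begin{equation}\label{CMN}
E(g)\leq 2h(g)^2,
\end{equation}
which at $\bar g$ is off by a factor of four. In negative curvature, \eqref{MN} and the inequality $h(g)^3\vol_g(M)\geq 8\vol_{\bar g}(M)$ of Besson, Courtois and Gallot \cite{BCG} give
$$E_{\bar\nu}(g)\leq \frac{h(g)}{h_L(g)}\cdot\frac{h(g)^2}{2},$$
and (ii) removes the first factor. That factor exceeds one unless the curvature is constant, by the solution of Katok's conjecture announced in \cite{OA}, which we do not use.

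A different sharp bound is due to Lowe and Neves \cite{LN}: if the scalar curvature is at least $-6$, then $E_{\bar\nu}(g)\leq 2$ (see \cite{JV} for cusped manifolds). Their hypothesis does not imply $h(g)\leq 2$, by \cite{KSX}.

\subsection{Applications}

Theorem \ref{main} has the following consequences.
\medskip

\noindent{\bf Liouville entropy.} We extend \eqref{MN}, and show that it cannot hold without some hypothesis on $g$.

\begin{thm}\label{liouville}
If $g$ has no conjugate points, then \eqref{MN} holds, with equality if and only if $g$ has constant sectional curvature. On the set of all metrics on $M$, the left side of \eqref{MN} is unbounded.
\end{thm}

One cannot replace $h_L$ by $h$ in \eqref{MN} either: the resulting inequality fails for every metric $e^{2u}\bar g$ with $u$ nonconstant (Section \ref{applications}).
\medskip

\noindent{\bf Minimal surface entropy.} The next result decides when (ii) holds for $E$ itself. Put $\kappa(M)=\sup_g E(g)/h(g)^2$, the supremum being over all metrics.

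\begin{cor}\label{full}
\begin{itemize}
\item[(a)] If $(M,\bar g)$ has no closed totally geodesic surface, then $\kappa(M)=1/2$, and the supremum is attained exactly by the metrics of constant curvature.
\item[(b)] If it has one, then $\kappa(M)>1/2$.
\item[(c)] If it has an embedded one, then $\kappa(M)=2$, so \eqref{CMN} is optimal.
\end{itemize}
\end{cor}

We do not determine $\kappa(M)$ when closed totally geodesic surfaces exist but none is embedded.
\medskip

\noindent{\bf Area ratio.} Gromov's area ratio $A(g/\bar g)$ is the average, over all tangent two-planes of $(M,\bar g)$, of the ratio between the area elements of $g$ and $\bar g$. The second inequality below extends \cite[Corollary 1.2]{MN}.

\begin{cor}\label{ratio}
Every metric satisfies $A(g/\bar g)\,h(g)^2\geq 4$. If $g$ has no conjugate points, then also $h_L(g)\vol_g(M)\leq 2A(g/\bar g)\vol_{\bar g}(M)$. In either case equality holds if and only if $g$ is a constant multiple of $\bar g$.
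\end{cor}

Here is an outline of the proof of Theorem \ref{main}. We replace each least area surface by a least area boundary in the corresponding quasi-Fuchsian cover, which can be controlled for any $g$. Part (i) then comes from counting crossings with geodesics, following the idea of \cite{MN}.

The bound \eqref{CMN} is what Katok's inequality for surfaces \cite{Ka} gives when the growth of a surface group is estimated by that of $\Gamma$. To improve it, we use that a random hyperbolic plane through $x$ passes near $y$ with probability about $e^{-d(x,y)}$, where $d$ is the hyperbolic distance. The average growth of planes in the metric $g$ is therefore governed by
$$\int_{\H^3} e^{-s\,d_g(x,y)-d(x,y)}\,dy,$$
which converges for $s>h(g)/2$. This does not bound the growth of an individual surface group. We turn it into an area bound by a calibration, adapted from the method of \cite{BCG}, whose norm needs to be controlled only on average.

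In both equality cases we find that every round circle at infinity bounds a convex totally geodesic surface for $g$. We show that this forces constant curvature, although neither these surfaces nor geodesics are known in advance to be determined by their boundaries.

\section{Preliminaries}\label{prelim}

Metrics on $M$ are lifted to $\H^3$. Distances, balls, areas and volumes without a subscript are hyperbolic, and $N_r(X)$ is the closed $r$-neighborhood of $X$. A \emph{plane} is a complete totally geodesic surface of $(\H^3,\bar g)$, and a \emph{circle} is a round circle in $S^2=\partial_\infty\H^3$. Fix $K\geq1$ with $K^{-2}\bar g\leq g\leq K^2\bar g$. The letters $C,c$ denote positive constants depending only on $(M,g)$.

\subsection{Minimal surface entropy}

For a conjugacy class $\Pi$ of quasi-Fuchsian surface subgroups of $\Gamma$, let $\area_g(\Pi)$ be the infimum of the $g$-areas of the immersions representing it. Let $\mathcal S_\eta(M)$ consist of the classes whose limit set is a $(1+\eta)$-quasi-circle. For small $\eta$, such a class contains a unique $\bar g$-minimal surface $\Sigma(\Pi)$, whose principal curvatures tend to zero uniformly with $\eta$ \cite{Se,Uh}. The tangent planes and the normalized area of $\Sigma(\Pi)$ define a probability measure $\nu_\Pi$ on the Grassmannian $Gr_2(M)$.

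Let $\bar\nu$ be the normalized volume of $Gr_2(M)$. Let $\mathcal S_{\eta,\bar\nu}(M)\subset\mathcal S_\eta(M)$ consist of the classes for which $\nu_\Pi$ is within $\eta$ of $\bar\nu$, in a fixed distance inducing the weak topology. This set is nonempty \cite[Proposition 6.1]{LN}. One defines
$$E_{\bar\nu}(g)=\lim_{\eta\to0}\liminf_{L\to\infty}4\pi\frac{\ln\#\{\Pi\in\mathcal S_{\eta,\bar\nu}(M):\area_g(\Pi)\leq L\}}{L\ln L},$$
and $E(g)$ is defined in the same way with $\mathcal S_\eta(M)$. By Proposition 2.1 of \cite{MN} and the paragraph after it, whose proofs do not involve the curvature of $g$,
\begin{equation}\label{EA}
E_{\bar\nu}(g)=\frac2\A,\qquad \A=\lim_{\eta\to0}\ \inf_{\Pi\in\mathcal S_{\eta,\bar\nu}(M)}\frac{\area_g(\Pi)}{\area(\Pi)},
\end{equation}
and the same formula with $\mathcal S_\eta(M)$ gives $E(g)$.

\subsection{Geodesic stretch and volume entropy}

Let $m$ be the Liouville probability measure on $T^1_gM$, let $\varphi_t$ be the geodesic flow, and let $c_v$ be a lift to $\H^3$ of the $g$-geodesic with initial vector $v$. The geodesic stretch is
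\begin{equation}\label{stretch}
i(g,\bar g)=\inf_{T>0}\frac1T\int d(c_v(0),c_v(T))\,dm(v).
\end{equation}
By subadditivity this is also the limit as $T\to\infty$.

The volume entropy $h(g)$ is the exponential growth rate of the volumes of balls in $(\H^3,g)$. Define
$$\theta=\inf\Big\{s>0:\int_{\H^3}e^{-s\,d_g(x,y)-d(x,y)}\,dy<\infty\Big\}\geq \frac1K .$$
This number does not depend on $x$. It gives a point on the Manhattan curve of the two metrics, in the sense of Burger \cite{Bu}. If $s>h(g)/2$, choose $1<p<2$ with $sp>h(g)$, and let $q>2$ be the conjugate exponent. Then $e^{-s\,d_g(x,\cdot)}\in L^p$ and $e^{-d(x,\cdot)}\in L^q$, so H\"older's inequality gives
\begin{equation}\label{holder}
\theta\leq h(g)/2.
\end{equation}

If $g$ has constant curvature, then by Mostow rigidity it is the pullback of some $a^2\bar g$ by a diffeomorphism homotopic to the identity. In that case $\A=a^2$, $h(g)=h_L(g)=2/a$, $i(g,\bar g)=1/a$ and $\vol_g(M)=a^3\vol(M)$. So equality holds in Theorem \ref{main} and in \eqref{MN}, and only the converse implications remain to be proved.

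\subsection{Equidistributed surfaces}

By \eqref{EA} we can fix $\Pi_j\in\mathcal S_{\eta_j}(M)$ with $\eta_j\to0$ such that, writing $\Sigma_j=\Sigma(\Pi_j)$ and $|\Sigma_j|=\area(\Sigma_j)$,
$$\nu_{\Pi_j}\to\bar\nu\qquad\text{and}\qquad \area_g(\Pi_j)/|\Sigma_j|\to\A .$$
A double cover does not change $\nu_{\Pi_j}$ or increase the ratio, so we may take $\Sigma_j$ orientable. We may also assume that its principal curvatures are at most $1/10$ in absolute value.

Write $\Sigma_j=D_j/G_j$ with $G_j<\Gamma$ and $D_j\subset\H^3$. The normal exponential map of $D_j$ is a diffeomorphism onto $\H^3$ \cite{Uh}. Let $p_j$ be the normal projection to $D_j$ and $\rho_j$ the signed distance to $D_j$; both descend to $\H^3/G_j$. With $B$ the shape operator, the hyperbolic metric is $d\rho_j^2+|(\cosh\rho_j+B\sinh\rho_j)\,dp_j|^2$. Hence
\begin{equation}\label{normal}
|dp_j|\leq \frac{2}{\cosh\rho_j},\qquad \Delta\rho_j\geq1\ \text{ on }\{\rho_j\geq1\},\qquad \area(D_j\cap B_r(x))\leq Ce^{2r}.
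\end{equation}
Suppose that $\phi_j\in\Gamma$ and that tangent planes of $\phi_jD_j$ converge to a tangent plane of a plane $P$. Then $\phi_jD_j\to P$ smoothly on compact sets, with multiplicity one.

Let $\nu$ be the M\"obius invariant measure on circles for which the planes meeting a segment of length $l$ have measure $\pi l$. Proposition 3.1 of \cite{MN} states that the counting measure on the limit sets of the $\phi D_j$, $\phi G_j\in\Gamma/G_j$, divided by $|\Sigma_j|$, converges on the space of quasi-circles to $\nu/(2\pi\vol(M))$.

Fix $r>0$. The planes separating $\overline B_r(x)$ from $\overline B_r(y)$ have measure at least $\pi d(x,y)-2\pi_r$, where $\pi_r$ is the measure of the planes meeting a closed ball of radius $r$. The minimal disk spanning a quasi-circle close to the boundary of such a plane still separates the two balls. Therefore, with $C_r=2\pi_r/\pi$,
\begin{equation}\label{crofton}
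\liminf_{j\to\infty}\frac{\#\{\phi G_j:\phi D_j\text{ separates }\overline B_r(x)\text{ from }\overline B_r(y)\}}{|\Sigma_j|}\geq\frac{d(x,y)-C_r}{2\vol(M)}.
\end{equation}

\section{Minimizing boundaries and walls}

\subsection{Minimizing boundaries}

We use the standard regularity and compactness theorems for perimeter minimizers in dimension three \cite[\S37]{Si}. The first lemma is a trapping result of the kind proved by Bangert and Lang \cite{BL}. We include a proof for our setting.

\begin{lemm}\label{trap}
There are $R,r_0>0$, independent of $j$, and open sets $\Omega_j\subset\H^3/G_j$ whose boundaries $S_j$ are smooth closed embedded surfaces, such that:
\begin{itemize}
\item[(a)] $\{\rho_j<-R\}\subset\Omega_j\subset\{\rho_j<R\}$;
\item[(b)] $\area_g(S_j)\leq\area_g(\Pi_j)$;
\item[(c)] $\Omega_j$ minimizes $g$-perimeter in every ball of radius $r_0$.
\end{itemize}
\end{lemm}

\begin{proof}
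We omit the index $j$, and take $r_0<1/2$ smaller than the injectivity radius of $M$. Given $r>0$, let $\Omega$ minimize $g$-perimeter among the sets with $\{\rho<-r\}\subset\Omega\subset\{\rho<r\}$.

If $U\subset\{\rho>0\}$, then $\Omega\setminus U$ is a competitor. Let $\psi\geq0$ be a locally Lipschitz function vanishing on $\{\rho\leq1\}$. For almost every $t>0$, taking $U=\{\psi>t\}$ shows that the hyperbolic perimeter of $\Omega$ in $U$ is at most $K^4\area(\Omega\cap\{\psi=t\})$. Integration in $t$ gives $\int_{\partial^*\Omega}\psi\leq K^4\int_\Omega|\nabla\psi|$. Applying the divergence theorem to $\psi\nabla\rho$ and using \eqref{normal}, we obtain
\begin{equation}\label{cheeger}
\int_\Omega\psi\leq K_1\int_\Omega|\nabla\psi|,\qquad K_1=K^4+1.
\end{equation}
The same comparison with $U$ a ball, together with the isoperimetric inequality, gives the usual density estimate: $\vol(\Omega\cap B_{r_0}(x_0))\geq c$ for every $x_0$ in the support of $1_\Omega$ with $\rho(x_0)\geq2$.

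Fix such an $x_0$, and put $\epsilon=1/(4K_1)$ and $u(x)=\exp(-2\,d_\Sigma(p(x_0),p(x)))$. By \eqref{normal} there is $r_1\geq1$, depending only on $K$, with $|\nabla u|\leq\epsilon u$ on $\{\rho\geq r_1\}$. Also $\int_\Sigma u\leq C$, because the curvature of $\Sigma$ is at least $-1.01$. Let $\chi(\rho)$ increase linearly from $0$ to $1$ on $[r_1,r_1+1]$ and be constant on either side. Inserting $\psi=\chi(\rho)e^{\epsilon\rho}u$ in \eqref{cheeger} gives
$$\int_\Omega\psi\leq\frac12\int_\Omega\psi+K_1\int_{\{r_1\leq\rho\leq r_1+1\}}e^{\epsilon\rho}u ,$$
so $\int_\Omega\psi\leq C$. If $\rho(x_0)\geq r_1+2$, the density estimate gives $\int_\Omega\psi\geq ce^{\epsilon\rho(x_0)}$. Thus $\rho(x_0)$ is bounded independently of $r$ and $j$. Arguing in the same way with the complement of $\Omega$, we get (a).

It follows that the minimum is the same for all $r\geq R+1$, and that a minimizer for $r=R+1$ satisfies (c). Its boundary is then smooth. Finally, an immersion in $\Pi$ lifts to a homotopy equivalence into $\H^3/G$, whose image separates the two ends. The component of the complement of this image that contains the lower end is a competitor for large $r$. This gives (b).
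\end{proof}

Let $\tilde S_j\subset\H^3$ be the preimage of $S_j$. Integrals over $S_j$ and $\tilde S_j$ are taken with respect to $g$-area. By (c), $\tilde S_j$ has uniformly bounded area in unit balls. The next lemma is modeled on \cite[Section 6]{CMN}.

\begin{lemm}\label{select}
Let $f_j\geq0$ be $G_j$-invariant functions on $\tilde S_j$ with $\int_{S_j}f_j=o(|\Sigma_j|)$, and let $P$ be any plane. Along a subsequence there are $\phi_j\in\Gamma$ such that:
\begin{itemize}
\item[(a)] $\phi_j\tilde S_j$ converges smoothly on compact sets, with multiplicity one, to a properly embedded surface $S\subset N_R(P)$;
\item[(b)] $S$ bounds an open set that contains one component of $\H^3\setminus N_R(P)$ and misses the other;
\item[(c)] the integral of $f_j\circ\phi_j^{-1}$ over $\phi_j\tilde S_j\cap X$ tends to zero for every compact set $X$.
\end{itemize}
\end{lemm}

\begin{proof}
For $y\in D_j$ put $F_{j,L}(y)=\int_{\tilde S_j\cap B_L(y)}f_j$. By Fubini's theorem and \eqref{normal}, $\int_{\Sigma_j}F_{j,L}\leq Ce^{2L}\int_{S_j}f_j$. So there are $L_j\to\infty$ and $\delta_j\to0$ such that $F_{j,L_j}\leq\delta_j$ outside a subset of $\Sigma_j$ of area $\delta_j|\Sigma_j|$.

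Since $\nu_{\Pi_j}\to\bar\nu$, every nonempty open subset of $Gr_2(M)$ contains, for large $j$, the tangent plane of $\Sigma_j$ at a point where $F_{j,L_j}\leq\delta_j$. Hence we can choose such points $y_j\in D_j$, and $\phi_j\in\Gamma$, so that $\phi_j(y_j,T_{y_j}D_j)$ converges to a tangent plane of $P$. This gives (c) and $\phi_jD_j\to P$. Parts (a) and (b) follow from Lemma \ref{trap} and compactness.
\end{proof}

\subsection{Walls}

In this subsection geodesics are those of $(\H^3,g)$, and a \emph{line} is a complete minimizing geodesic. Minimizing geodesics are uniform hyperbolic quasi-geodesics. By the Morse lemma, a line has two distinct endpoints in $S^2$, and minimizing segments whose ends tend to a point $\zeta\in S^2$ tend to $\zeta$. A set is \emph{convex} if it contains every minimizing segment between two of its points.

A \emph{wall} is a connected, properly embedded, totally geodesic surface $W\subset(\H^3,g)$ which, for some plane $P$, lies in $N_R(P)$ and separates the two components of $\H^3\setminus N_R(P)$. Then $W$ is within Hausdorff distance $R$ of $P$, so $\partial_\infty W=\partial_\infty P$. The two sides $W^\pm$ of $W$ correspond to the two disks bounded by this circle. We say that $W$ is
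\begin{itemize}
\item of \emph{type I} if no geodesic meets it transversally at two different times;
\item of \emph{type II} if every geodesic contained in it is a line.
\end{itemize}

Walls of either type are convex. For type I, a segment with both ends in $W$ is tangent to $W$ at one of them, and so lies in $W$. For type II, a subsegment of a line is the only minimizing segment between its ends.

By convexity, the part of $W$ within $g$-distance $r$ of $z\in W$ is the exponential image of the $r$-disk in $T_zW$, for every $r$. Consequently, a sequence of walls of one type that meet a fixed compact set has a subsequence converging smoothly, with multiplicity one, to a wall. The boundary circles converge, and the limit has the same type.

\begin{prop}\label{walls}
Suppose that every circle bounds a wall of type I, or that every circle bounds a wall of type II. Then $g$ has constant sectional curvature.
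\end{prop}

In negative curvature this is contained in the proof of \cite[Theorem 1.2]{MN}, which uses that a wall is determined by its boundary.

\begin{proof}
All walls below have the given type. We begin with three facts.

(1) \emph{A line not contained in $W$ meets $W$ at most once, and transversally. The sides $W^\pm$ are convex.} Both statements follow from the convexity of $W$. In particular, a line with both endpoints in one open disk bounded by $\partial_\infty W$ lies on the corresponding side. A ray in $W^\pm$ ends in the corresponding closed disk.

(2) \emph{If $Y\subset W$ and both $Y$ and $W\setminus Y$ accumulate at $\zeta\in S^2$, then so does the frontier of $Y$ in $W$.} To see this, join points of $Y$ and of $W\setminus Y$ near $\zeta$ by minimizing segments.

(3) \emph{If $\partial_\infty W$ and $\partial_\infty W'$ cross at $\xi,\xi'$, then $W\cap W'$ is a line with endpoints $\xi,\xi'$.} Distinct walls are transverse, so $W\cap W'$ is a properly embedded curve. It is convex, hence connected. By (2) applied to $Y=W\cap W'^+$, it accumulates at $\xi$ and $\xi'$.

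Call a pair $(W,W')$ of distinct walls a \emph{wedge} if they have the same boundary circle and contain a common line. This line is then all of $W\cap W'$.
\medskip

{\bf Claim 1:} Only countably many circles bound wedges.
\medskip

The space of wedges, with the topology of convergence on compact sets, is second countable. So it suffices to show that the circle is a locally constant function of the wedge.

Let $(W,W')$ be a wedge with circle $\sigma$ and common line $\gamma$. Label the sides of both walls by the same two disks. Choose $\zeta,\zeta'\in\sigma$ in different arcs between the endpoints of $\gamma$, and a wall $V$ whose circle crosses $\sigma$ at $\zeta,\zeta'$. Then $\gamma$ meets $V$ at a single point $x$. By (3), $\ell=W\cap V$ and $\ell'=W'\cap V$ are lines through $x$ with endpoints $\zeta,\zeta'$. By (1), $\ell$ crosses $W'$ and $\ell'$ crosses $W$ transversally at $x$. Let $\ell_+$ and $\ell'_+$ be their open rays from $x$ to $\zeta$.

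Suppose that $\ell_+\subset W'^+$ and $\ell'_+\subset W^+$. Then the frontier in $V$ of $Y=V\cap W^+\cap W'^+$ is contained in $\{x\}\cup\ell_+\cup\ell'_+$. But both $Y$ and $V\setminus Y$ accumulate at $\zeta'$, which contradicts (2). The case of two minus signs is excluded in the same way. After relabeling, we thus have $\ell_+\subset W'^+$ and $\ell'_+\subset W^-$.

Now let $(W_1,W_1')$ be a wedge close to $(W,W')$, with circle $\sigma_1$. By transversality and (1), $\ell$ crosses into $W_1'^+$ and stays there, while $\ell'$ crosses into $W_1^-$ and stays there. Their common endpoint $\zeta$ lies in both closed disks bounded by $\sigma_1$, so $\zeta\in\sigma_1$. Using three different points $\zeta$, we get $\sigma_1=\sigma$ for all nearby wedges. This proves Claim 1.
\medskip

{\bf Claim 2:} For a dense set of pairs $\{\xi,\xi'\}\subset S^2$, the walls whose circles contain $\xi$ and $\xi'$ cover $\H^3$.
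\medskip

After a small perturbation, a given pair lies on a circle $\sigma_0$ that bounds no wedge. Choose a M\"obius coordinate $z$ in which $\sigma_0=\R\cup\{\infty\}$ and the pair is $\{-1,1\}$. Let $W_0$ be a wall bounded by $\sigma_0$.

For $t>0$, the wall $W_0$ contains a line with endpoints $\pm t$, by (3). Let $U_t\subset W_0$ be the smallest convex set containing all such lines. If $t<r<t'$, then by (1) a wall bounded by $\{|z|=r\}$ separates $U_t$ from $U_{t'}$. So the sets $U_t$ are pairwise disjoint. If there are two lines for the same $t$, then $U_t$ contains a small nondegenerate geodesic triangle and has interior in $W_0$. This can happen for only countably many $t$. By Claim 1, the circles bounding wedges meet $\sigma_0$ in a countable set. We can therefore choose $t$ arbitrarily close to $1$ such that $W_0$ contains a unique line $\ell$ with endpoints $\pm t$, and no circle through $t$ bounds a wedge.

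Let $\Theta$ be the compact space of walls containing $\ell$. By (3), it includes every wall whose circle passes through $\pm t$ and differs from $\sigma_0$. It also includes $W_0$. So $\partial_\infty$ maps $\Theta$ continuously onto the pencil of circles through $\pm t$. This map is injective because none of these circles bounds a wedge. Hence $\Theta$ is homeomorphic to $S^1$.

Fix $x\in\ell$. The map $W\mapsto T_xW$ is a continuous injection of $\Theta$ into the projective line of two-planes containing $T_x\ell$, so it is onto. Every geodesic from $x$ thus lies in a wall of $\Theta$. This proves Claim 2.
\medskip

Suppose that at some point $q$ the Ricci tensor is not a multiple of $g$. It then has a simple eigenvalue, with an eigenvector $e$. By the Codazzi equation, the normal of a wall is an eigenvector of the Ricci tensor. So every wall through $q$ contains the geodesic $\gamma$ tangent to $e$, except for at most one wall, which is normal to $e$. In the applications of Claim 2 that follow, we take the pairs off the circle of this exceptional wall.

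Claim 2 gives a wall $W_1\supset\gamma$. Applied to a pair separated by $\partial_\infty W_1$, it gives a wall $W_2\supset\gamma$ whose circle crosses $\partial_\infty W_1$. By (3), $\gamma$ is a line. Now apply Claim 2 to a pair that does not lie on a common circle with the two endpoints of $\gamma$. The resulting wall through $q$ cannot contain $\gamma$, a contradiction. So $g$ is Einstein by Schur's lemma, and in dimension three this means constant curvature.
\end{proof}

\section{Proof of Theorem \ref{main} (i)}

For $v\in T^1_gM$ and $T>0$, let $n_j(v,T)$ be the number of pairs $(t,\phi G_j)\in[0,T]\times\Gamma/G_j$ with $c_v(t)\in\phi\tilde S_j$. Let $k_j(v,T)\leq n_j(v,T)$ be the number of cosets that occur in these pairs. Santal\'o's formula gives
$$\int n_j(v,T)\,dm(v)=\frac{T\area_g(S_j)}{2\vol_g(M)}.$$
If $\phi D_j$ separates the closed balls of radius $R$ about $c_v(0)$ and $c_v(T)$, then $c_v([0,T])$ meets $\phi\tilde S_j$, by Lemma \ref{trap} (a). Using \eqref{crofton}, Fatou's lemma, \eqref{stretch} and Lemma \ref{trap} (b), we get
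\begin{equation}\label{chain}
\frac{T\,i(g,\bar g)-C}{2\vol(M)}\leq\liminf_{j\to\infty}\frac{\int k_j\,dm}{|\Sigma_j|}\leq\limsup_{j\to\infty}\frac{\int n_j\,dm}{|\Sigma_j|}\leq\frac{T\A}{2\vol_g(M)}.
\end{equation}
Dividing by $T$ and letting $T\to\infty$ gives $i(g,\bar g)\vol_g(M)\leq\A\vol(M)$. By \eqref{EA}, this is (i).

Suppose that equality holds, and put
$$e_j(T)=\frac1{|\Sigma_j|}\int\big(n_j(v,T)-k_j(v,T)\big)\,dm(v)\geq0.$$
By \eqref{chain}, $\limsup_je_j(T)\leq C$ for all $T$. Along almost every orbit $n_j$ is additive and $k_j$ is subadditive, so $e_j(lT)\geq l\,e_j(T)$ for every positive integer $l$. Hence $e_j(T)\to0$ for each $T$.

Let $N$ be the unit normal of $\tilde S_j$ for $g$. For $x\in\tilde S_j$, let $f_j^T(x)$ be the integral of $|g(v,N)|$ over the unit vectors $v$ at $x$ whose geodesic meets $\tilde S_j$ at some time in $(0,T]$. The difference $n_j(v,2T)-k_j(v,2T)$ is at least the number of crossings in $[0,T]$ that are followed, within time $T$, by another crossing of the same translate. Santal\'o's formula therefore gives
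$$\frac{T}{4\pi\vol_g(M)}\int_{S_j}f_j^T\leq|\Sigma_j|\,e_j(2T).$$
So if $T_j\to\infty$ slowly enough, Lemma \ref{select} applies to $f_j=f_j^{T_j}$. Given a plane $P$, let $S$ be the limit surface it provides.

No geodesic meets $S$ transversally at two different times. Otherwise the same would hold for all nearby geodesics and for $\phi_j\tilde S_j$ with $j$ large, contradicting Lemma \ref{select} (c). If the second fundamental form of $S$ were nonzero on some tangent vector, a small perturbation of the geodesic in that direction would cross $S$ twice transversally. Thus $S$ is totally geodesic. A segment joining two points of $S$ is tangent to $S$ at one end and hence lies in $S$, so $S$ is connected. Therefore $S$ is a wall of type I bounded by $\partial_\infty P$. Since $P$ is arbitrary, Proposition \ref{walls} shows that $g$ has constant curvature. \qed

\section{Proof of Theorem \ref{main} (ii)}

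We prove that $\theta^2\A\geq1$, and that equality implies constant curvature. By \eqref{EA} and \eqref{holder} this gives the stronger statement
$$E_{\bar\nu}(g)\leq2\theta^2\leq\tfrac12h(g)^2,$$
with rigidity already in the first inequality.

\subsection{Weights}

Fix $\theta<s\leq\theta+1$ and $T\geq1$, and define the $\Gamma$-invariant function
$$w(x,y)=\exp\big(-s\,d_g(x,y)-2\,(d(x,y)-T)_+\big).$$
By \eqref{normal}, the second term makes $(1+d(x,\cdot))\,w(x,\cdot)$ integrable over $D_j$. For fixed $s$ and $T$, the tails of this integral are small uniformly in $j$ and $x$. For $x\in\H^3$, define a probability measure on $D_j$ and its first moment by
$$d\pi_x(y)=\frac{w(x,y)\,dA(y)}{Z(x)},\quad Z(x)=\int_{D_j}w(x,y)\,dA(y),\quad Q(x)=\int d(x,y)\,d\pi_x(y).$$
The $g$-gradient of $\ln w(\cdot,y)$ has norm at most $s$ where $d(\cdot,y)<T$, and at most $s+2K$ everywhere. It follows that
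\begin{equation}\label{harnack}
\pi_x\leq e^{Cd(x,x')}\pi_{x'}.
\end{equation}
By Markov's inequality it also follows that, for almost every $x\in\tilde S_j$,
\begin{equation}\label{gradient}
\int|\nabla_x\ln w(x,y)|_g^2\,d\pi_x(y)\leq s^2+C_0\frac{Q(x)}T,
\end{equation}
where the gradient is taken along $\tilde S_j$ and $C_0$ depends only on $(M,g)$.

\begin{lemm}\label{moment}
There is a constant $\Lambda_s<\infty$, independent of $T$, such that
$$\limsup_{j\to\infty}\frac1{|\Sigma_j|}\int_{S_j}Q\leq\Lambda_s .$$
\end{lemm}

\begin{proof}
For $z\in D_j$ put $J_j(z)=\int_{D_j}(1+d(z,y))\,w(z,y)\,dA(y)$. Let $x\in\tilde S_j$. By Lemma \ref{trap} (a), the set $D_j\cap B_{R+1}(x)$ has area at least $c$, so $Z(x)\geq c$. For $z$ in this set we have $w(x,\cdot)\leq Cw(z,\cdot)$, and hence $Q(x)\leq CJ_j(z)$. Average over $z$, integrate over $S_j$, and use the local area bound for $\tilde S_j$. This gives $\int_{S_j}Q\leq C\int_{\Sigma_j}J_j$.

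For $(z,V)\in Gr_2(\H^3)$, define $J(z,V)$ by the same integral as $J_j(z)$, taken over the plane tangent to $V$. This is a continuous function on $Gr_2(M)$. Since the $D_j$ approach their tangent planes and the tails are uniformly small, $J_j(z)-J(z,T_zD_j)\to0$ uniformly. By equidistribution,
$$\frac1{|\Sigma_j|}\int_{\Sigma_j}J_j\to\int J\,d\bar\nu .$$
A hyperbolic circle of radius $r$ has length $2\pi\sinh r$, and a sphere has area $4\pi\sinh^2r$. So the average of $J(z,V)$ over $V$ equals
$$\int_{\H^3}\frac{(1+d(z,y))\,w(z,y)}{2\sinh d(z,y)}\,dy\leq\int_{\H^3}\frac{(1+d(z,y))\,e^{-s\,d_g(z,y)}}{2\sinh d(z,y)}\,dy.$$
The right side does not involve $T$. It is bounded in $z$ because $s>\theta$ and $M$ is compact.
\end{proof}

\subsection{The calibration}

Identify $D_j$ conformally with the Poincar\'e disk $\H^2$, so that $G_j$ acts as a cocompact Fuchsian group. Let $\lambda_y$ be the harmonic measure of $y\in\H^2$ on the boundary circle $\mathbb S$. Then
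$$\mu_x=\int\lambda_y\,d\pi_x(y),\qquad x\in\H^3,$$
is a $G_j$-equivariant family of probability measures on $\mathbb S$ with positive densities. It is locally Lipschitz in $x$ for the total variation norm. By Rademacher's theorem, Fubini's theorem and dominated convergence, it is differentiable almost everywhere along $\tilde S_j$.

For absolutely continuous signed measures $\tau_1,\tau_2$ of total mass zero on $\mathbb S$, put
$$\varpi(\tau_1,\tau_2)=4\pi\int_{\mathbb S}\tau_1([\xi_0,\xi])\,d\tau_2(\xi).$$
This bilinear form is bounded, skew-symmetric, independent of $\xi_0$, and invariant under $G_j$. Define a two-form on $S_j$ by $\omega(e_1,e_2)=\varpi(\partial_{e_1}\mu,\partial_{e_2}\mu)$. We orient $S_j=\partial\Omega_j$ so that $p_j:S_j\to\Sigma_j$ has degree one.

Let $e_1,e_2$ be a positive $g$-orthonormal basis of $T_x\tilde S_j$. Choose an orientation-preserving coordinate $t_x:\mathbb S\to\R/\Z$ in which $\mu_x$ is Lebesgue measure. Write $\partial_{e_k}\mu_x=(\alpha_k\circ t_x)\mu_x$ and $\alpha=\alpha_1+i\alpha_2$. Let $\hat\alpha(n)$ be the Fourier coefficients of $\alpha$, and put $\beta=\hat\alpha(1)$. Norms below are those of $L^2(\R/\Z)$.

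\begin{lemm}\label{calibration}
We have $\int_{S_j}\omega\geq|\Sigma_j|$ and, almost everywhere on $S_j$,
$$\omega(e_1,e_2)\leq\|\alpha\|^2-\tfrac12\|\alpha-\beta e^{2\pi it}\|^2,\qquad\|\alpha\|^2\leq s^2+C_0\,Q/T.$$
\end{lemm}

\begin{proof}
The function $\alpha$ has mean zero, and $\omega(e_1,e_2)$ is $4\pi$ times the signed area enclosed by a primitive of $\alpha$. As in Hurwitz's proof of the isoperimetric inequality,
\begin{equation}\label{hurwitz}
\omega(e_1,e_2)=\sum_{n\neq0}\frac{|\hat\alpha(n)|^2}{n}\leq|\beta|^2+\frac12\sum_{n\neq0,1}|\hat\alpha(n)|^2 .
\end{equation}
This is the first pointwise bound.

Let $b_k(y)=\partial_{e_k}\ln w(x,y)$, and let $\bar b_k$ be its $\pi_x$-mean. Then
$$\partial_{e_k}\mu_x=\int(b_k-\bar b_k)\,\lambda_y\,d\pi_x(y).$$
So $\alpha_k\circ t_x$ is the conditional expectation of $b_k-\bar b_k$ given $\xi$, for the probability measure $d\lambda_y(\xi)\,d\pi_x(y)$. Hence $\|\alpha\|^2\leq\int(b_1^2+b_2^2)\,d\pi_x$, and \eqref{gradient} gives the second bound.

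Let $\omega'$ be the form defined in the same way by the family $\mu'_x=\lambda_{p_j(x)}$. Then
$$\omega-\omega'=\tfrac12\,d\big[\varpi(\mu-\mu',\,d\mu+d\mu')\big]$$
in the sense of distributions. For smooth families this follows from bilinearity and skew-symmetry, and in our case it follows by mollifying in charts. The one-form in brackets is $G_j$-invariant, so $\int_{S_j}\omega=\int_{S_j}\omega'$.

For the family $y\mapsto\lambda_y$ on $\H^2$, differentiating the Poisson kernel gives $\alpha=e^{2\pi it}$ in a suitable frame. By the identity in \eqref{hurwitz}, $\omega'$ is the pullback by $p_j$ of the Poincar\'e area form. Thus $\int_{S_j}\omega=2\pi|\chi(\Sigma_j)|$. This is at least $|\Sigma_j|$, because the minimal surface $\Sigma_j$ has curvature at most $-1$.
\end{proof}

Lemma \ref{calibration} gives
$$|\Sigma_j|\leq s^2\area_g(S_j)+\frac{C_0}{T}\int_{S_j}Q .$$
By Lemmas \ref{trap} and \ref{moment}, $1\leq s^2\A+C_0\Lambda_s/T$. Letting $T\to\infty$ and then $s\to\theta$, we obtain $\theta^2\A\geq1$.

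\subsection{The case of equality}

Assume that $\theta^2\A=1$. By Lemma \ref{moment} and a diagonal argument, we can pass to a subsequence and choose parameters $s_j\to\theta$ and $T_j\to\infty$ for $S_j$ so that $\int_{S_j}Q/T_j=o(|\Sigma_j|)$. By Lemma \ref{calibration}, the function
$$f_j=\frac Q{T_j}+\Big(s_j^2+C_0\frac Q{T_j}-\|\alpha\|^2\Big)+\frac12\|\alpha-\beta e^{2\pi it}\|^2$$
is a sum of three nonnegative terms, and
$$\int_{S_j}f_j\leq s_j^2\area_g(S_j)-|\Sigma_j|+o(|\Sigma_j|)=o(|\Sigma_j|).$$

Given a plane $P$, apply Lemma \ref{select} and translate everything by $\phi_j$, so that $\tilde S_j\to S$. We now restore the index $j$ on $\alpha$, $\beta$ and the measures. In $L^1_{loc}$ we have
\begin{equation}\label{limits}
Q/T_j\to0,\qquad\|\alpha_j-\beta_je^{2\pi it}\|^2\to0,\qquad|\beta_j|^2\to\theta^2.
\end{equation}
A generic path joining the two components of $\H^3\setminus N_R(P)$ crosses $S$ an odd number of times. So it crosses some component $W$ of $S$ an odd number of times, and $W$ separates those two components. We show that $W$ is a wall of type II.

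Fix $o\in\H^3$, and identify $\mathbb S$ with $\R/\Z$ so that $\mu^j_o$ is Lebesgue measure. Put $H_j(x,t)=\mu_x^j([0,t])$, and use $H_j(x,\cdot)$ as the coordinate $t_x$. By \eqref{harnack}, the $H_j$ are locally uniformly Lipschitz on $\H^3\times[0,1]$, and $\partial_tH_j\geq e^{-Cd(o,x)}$. A subsequence converges locally uniformly to a function $H$. Each $H(x,\cdot)$ is strictly increasing and is the distribution function of a measure $\mu_x$.
\medskip

{\bf Claim 1:} For $x,x'\in\H^3$ there is $a>0$ such that
$$a\,e^{-\theta d_g(x,x')}\mu_{x'}\leq\mu_x\leq a\,e^{\theta d_g(x,x')}\mu_{x'}.$$

By \eqref{limits}, there is a bounded sequence $x_j\in\tilde S_j$ with $Q(x_j)/T_j\to0$. By \eqref{harnack} and Markov's inequality, both $\pi^j_x$ and $\pi^j_{x'}$ give mass $o(1)$ to the complement of $B_{T_j}(x)\cap B_{T_j}(x')$. For $y$ in this intersection, $|\ln w(x,y)-\ln w(x',y)|\leq s_jd_g(x,x')$. The claim follows, with $a$ a subsequential limit of the ratios $Z(x')/Z(x)$, which are bounded above and away from zero.
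\medskip

{\bf Claim 2:} There are an identification of $\R/\Z$ with $\partial_\infty\H^2$ and an isometry $F:(W,\theta^2g)\to\H^2$ such that $\mu_x=\lambda_{F(x)}$ for all $x\in W$.
\medskip

Locally, write $\tilde S_j$ as a graph over $W$ and choose positive orthonormal frames that converge smoothly. We record gradients as complex numbers, $\nabla u=\partial_{e_1}u+i\,\partial_{e_2}u$. Put $q(r)=(e^{2\pi ir}-1)/(2\pi i)$. By \eqref{limits}, for each $t$,
$$\nabla H_j(\cdot,t)=\int_0^{H_j(\cdot,t)}\alpha_j(r)\,dr=\beta_j\,q(H_j(\cdot,t))+o(1)\quad\text{in }L^2_{loc}.$$
If $\beta$ is a weak limit of a subsequence of the $\beta_j$, we obtain
\begin{equation}\label{riccati}
\nabla H(\cdot,t)=\beta\,q(H(\cdot,t))\quad\text{almost everywhere on }W.
\end{equation}

Take $0<t_1<t_2<1$, and put $I=\operatorname{Im}\big(\overline{q(H(\cdot,t_1))}\,q(H(\cdot,t_2))\big)$. This function does not vanish, since three distinct points of a circle are not collinear. By \eqref{limits}, the Jacobians of the maps $(H_j(\cdot,t_1),H_j(\cdot,t_2))$ converge in $L^1_{loc}$ to $\theta^2I$. By \eqref{riccati}, the Jacobian of the limit map is $|\beta|^2I$. Jacobians of uniformly Lipschitz maps are weakly continuous under uniform convergence, so $|\beta|=\theta$ almost everywhere.

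Put $z_t=e^{2\pi iH(\cdot,t)}$. Since $\bar z_t=z_t^{-1}$, equation \eqref{riccati} expresses each $\partial_{e_k}z_t$ as a quadratic polynomial in $z_t$ whose coefficients do not depend on $t$. This is a Riccati equation, so the cross-ratio of any four of the functions $z_t$ has zero derivative and is constant on $W$.

Fix $x_0\in W$, and identify $\R/\Z$ with $\partial_\infty\H^2$ by $t\mapsto z_t(x_0)$. For each $x\in W$, the map $z_t(x_0)\mapsto z_t(x)$ preserves orientation and cross-ratios, so it is a M\"obius transformation of the disk. It carries $\mu_x$ to Lebesgue measure. Therefore $\mu_x=\lambda_{F(x)}$ for a unique $F(x)\in\H^2$. Recall that
\begin{equation}\label{poisson}
\max\,\ln\frac{d\lambda_y}{d\lambda_{y'}}=d_{\H^2}(y,y')=-\min\,\ln\frac{d\lambda_y}{d\lambda_{y'}}.
\end{equation}
With Claim 1, this shows that $F$ is Lipschitz.

At almost every $x$, the density of $\partial_{e_k}\lambda_{F(x)}$ with respect to $\lambda_{F(x)}$ is $\langle dF(e_k),\xi\rangle$, where $\xi$ is the unit vector at $F(x)$ pointing to the boundary point. In a suitable positive frame at $F(x)$ we have $\xi=e^{2\pi it_x}$. So \eqref{riccati} reads
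$$\langle dF(e_1),\xi\rangle+i\,\langle dF(e_2),\xi\rangle=\beta\xi\quad\text{for all }\xi .$$
This says that $dF$ is multiplication by $\bar\beta$. Hence $F$ is holomorphic, and it is a local isometry from $(W,\theta^2g)$ to $\H^2$. Since $W$ is complete, $F$ is a covering and therefore an isometry. This proves Claim 2.
\medskip

Let $d_W$ be the intrinsic distance of $(W,g)$. The two claims and \eqref{poisson} give
$$2\theta\,d_W(x,x')=2\,d_{\H^2}(F(x),F(x'))\leq2\theta\,d_g(x,x')\quad\text{for }x,x'\in W.$$
So $d_W=d_g$ on $W$. Every geodesic of $W$ minimizes $d_W$ by Claim 2, and is therefore a line of $(\H^3,g)$. Thus $W$ is a wall of type II bounded by $\partial_\infty P$. Since $P$ is arbitrary, Proposition \ref{walls} shows that $g$ has constant curvature. \qed

\section{Proof of Theorem \ref{liouville}, Corollary \ref{full}, and Corollary \ref{ratio}}\label{applications}

\noindent{\bf Proof of Theorem \ref{liouville}:} The first assertion follows from Theorem \ref{main} (i) and the next proposition, which in negative curvature is due to Knieper \cite{Kn}.

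\begin{prop}
If $g$ has no conjugate points, then $h_L(g)\leq2\,i(g,\bar g)$.
\end{prop}

\begin{proof}
Let $U_r(v)$ be the shape operator, at the base point of $v$, of the $g$-sphere of radius $r$ centered at $c_v(-r)$. As $r\to\infty$ it decreases to a bounded measurable limit $U(v)$. The formula of Freire and Ma\~n\'e \cite{FM} states that $h_L(g)=\int\operatorname{tr}U\,dm$.

Let $\mathcal J(v,t)$ be the volume density of $g$ in geodesic polar coordinates. Then
$$\partial_t\ln\mathcal J(v,t)=\operatorname{tr}U_t(\varphi_tv)\geq\operatorname{tr}U(\varphi_tv).$$
By the theorems of Birkhoff and Kingman, the limits
$$u(v)=\lim_{t\to\infty}\frac1t\int_0^t\operatorname{tr}U(\varphi_rv)\,dr,\qquad l(v)=\lim_{t\to\infty}\frac{d(c_v(0),c_v(t))}t$$
exist almost everywhere. Their integrals are $h_L(g)$ and $i(g,\bar g)$.

The exponential map of $g$ at any $x\in\H^3$ is a diffeomorphism. Hence for $s>2$, integrating over the unit vectors $v$ at $x$,
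$$\int\!\int_0^\infty\mathcal J(v,t)\,e^{-s\,d(x,c_v(t))}\,dt\,dv=\int_{\H^3}e^{-s\,d(x,y)}\,d\vol_g(y)<\infty .$$
The inner integral is thus finite for almost every $v$, and this forces $u(v)\leq s\,l(v)$. Integrate and let $s\to2$.
\end{proof}

For the second assertion, take a coordinate ball $\{|x|<10\}$ in $M$. Embed $X\times[-1,1]$ in $\{|x|<1\}$, where $(X,g_X)$ is a closed orientable hyperbolic surface. For $L\geq1$, choose a metric $g_L$ that equals $\bar g$ outside $\{|x|<1\}$ and equals $L^2(dr^2+\cos^2r\,g_X)$ on $X\times[-1,1]$.

Consider a unit speed geodesic $(y(t),r(t))$ of $dr^2+\cos^2r\,g_X$. The quantity $k=\cos^2r\,|\dot y|_{g_X}$ is constant along it, and $\cos r\geq k$. So the condition $k>\cos1$ defines a nonempty open invariant set of geodesics that stay in $X\times(-1,1)$. For these, $y(t)$ traces a geodesic of $X$ with speed at least $\cos1$, and the speed depends only on the initial values of $r$ and $\dot r$. Moving the initial direction of $y$ along an unstable horocycle shows that the top Lyapunov exponent is at least $\cos1$ on this set. Scaling by $L$ multiplies its volume by $L^3$ and divides the exponents by $L$. By Pesin's formula \cite{Pe}, $h_L(g_L)\vol_{g_L}(M)\geq c'L^2$, with $c'>0$ independent of $L$.

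For $|z|<1$, let $\Phi_z$ be the radial diffeomorphism from $M\setminus\{z\}$ onto $M\setminus\{|x-z|\leq2\}$ given by a fixed smooth profile and equal to the identity outside $\{|x-z|<5\}$. In the coordinate ball it multiplies area at $x$ by at most a constant times $|x-z|^{-2}$, which is integrable in $z$. So for each $\Pi$ there is $z\notin\Sigma(\Pi)$ such that $\Phi_z(\Sigma(\Pi))$ has area at most $C'\area(\Pi)$, with $C'$ independent of $\Pi$ and $L$. This surface belongs to $\Pi$ and avoids $\{|x|<1\}$. By \eqref{EA}, $E_{\bar\nu}(g_L)\geq2/C'$. Hence the left side of \eqref{MN} tends to infinity with $L$. \qed
\medskip

We also verify the remark made after Theorem \ref{liouville}. Let $g=e^{2u}\bar g$ with $u$ nonconstant, and put $\mathsf v=\vol_g(M)/\vol(M)$. Using the surfaces $\Sigma_j$ as competitors, equidistribution and H\"older's inequality give
$$\A\leq\frac1{\vol(M)}\int_Me^{2u}<\mathsf v^{2/3}.$$
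Therefore $E_{\bar\nu}(g)\,h(g)\,\mathsf v>2h(g)\,\mathsf v^{1/3}\geq4$, by \cite{BCG}.
\medskip

\noindent{\bf Proof of Corollary \ref{full}:} If there is no closed totally geodesic surface, then $E(g)=E_{\bar\nu}(g)$ for every metric \cite[Proposition 5.1]{MN}. So (a) follows from Theorem \ref{main} (ii).

Let $\Sigma$ be a closed totally geodesic surface. Its class lies in every $\mathcal S_\eta(M)$, so the formula \eqref{EA} for $E$ gives
\begin{equation}\label{geodesic}
E(g)\geq2\area(\Sigma)/\area_g(\Sigma).
\end{equation}
For (b) we use a first variation argument like that of \cite[Proposition 5.2]{MN}. Choose a smooth function $f$ with $\int_Mf=0$ and $f<0$ on $\Sigma$, and put $g_t=e^{2tf}\bar g$. The right side of \eqref{geodesic} equals $2$ at $t=0$ and has positive derivative there. By \cite{KKW}, the derivative of $h(g_t)$ at $t=0$ is $-2\int_Mf/\vol(M)=0$. Hence $E(g_t)>h(g_t)^2/2$ for small $t>0$.

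If $\Sigma$ is embedded, its lifts are planes at mutual distance at least $3\delta$ for some $\delta>0$. Let $g_L=f^2\bar g$, where $f\geq1$, $f=1$ on $\Sigma$, and $f=L$ outside $N_\delta(\Sigma)$. Then $E(g_L)\geq2$ by \eqref{geodesic}.

Put $r=\delta L/2$. A path in $\H^3$ of $g_L$-length at most $r$ has hyperbolic length at most $r$. Its part outside the $\delta$-neighborhoods of the lifts has hyperbolic length at most $\delta/2$. So either the whole path has hyperbolic length at most $\delta/2$, or it stays within $2\delta$ of a single lift. The points reached by such paths from a hyperbolic unit ball are therefore covered by $C'e^r$ hyperbolic unit balls, with $C'$ independent of $L$. Iterating gives $h(g_L)\leq1+(\ln C')/r$, which tends to $1$ as $L\to\infty$. Thus $\kappa(M)\geq2$, and \eqref{CMN} completes the proof of (c). \qed
\medskip

\noindent{\bf Proof of Corollary \ref{ratio}:} By \cite[Theorem 1.2]{LN}, every metric satisfies $A(g/\bar g)E_{\bar\nu}(g)\geq2$, with equality if and only if $g$ is a constant multiple of $\bar g$. Combining this with Theorem \ref{main} (ii) and with Theorem \ref{liouville} gives the two inequalities and their equality cases. \qed

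\end{document}
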